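\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}
\title{Galois averages and non-vanishing for $GL(3)$ $L$-functions in split prime towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
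\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\maketitle

\begin{abstract}
Let $\pi$ be a tempered cuspidal representation of $GL_3$ over an imaginary quadratic field. We evaluate the average of the central values $L(\frac12,\pi\otimes\chi)$ over the Galois orbit of a highly ramified character of a split prime $\Z_p$-extension. This gives Rohrlich's theorem in degree three for these towers: if $\pi$ is regular, of odd weight and of mixed signature, then only finitely many of the twists vanish at the centre. Neither ordinarity nor self-duality is assumed, and the centre may be the only critical point.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the non-vanishing of central $L$-values in abelian towers. We extend a theorem that is known in degree two to $L$-functions of degree three, by means of an asymptotic formula for a first moment. We begin with a short account of the problem.

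Let $\pi$ be a cuspidal automorphic representation of $GL_n$ over a number field, and suppose that $s=\frac12$ is critical for $L(s,\pi)$. Let $\chi$ run through the characters of an abelian extension that is ramified at finitely many places. Unless a root number forces vanishing, one expects that
\begin{equation}
	L(\tfrac12,\pi\otimes\chi)\neq 0 \quad\text{for all but finitely many }\chi. \label{eq:problem}
\end{equation}
For weight two newforms over $\Q$ this is a theorem of Rohrlich \cite{Ro84}. It is the analytic input for the finite generation of Mordell--Weil groups in cyclotomic towers. Over an imaginary quadratic field the closest relative of the cyclotomic tower is the $\Z_p$-extension unramified outside one split prime. Split prime power twists on $GL_2$ were treated by Kwon and Sun \cite{KS}, and Xu \cite{Xu26} has recently removed their class number hypothesis.

Two methods have been applied in higher degree. The first uses $p$-adic $L$-functions, see \cite{DJR20, Ja24}. It proves \eqref{eq:problem} in many cases, but it needs $\pi$ to be ordinary at $p$, and it needs a second critical point at which non-vanishing is already known. The second method is analytic and stops just short of the centre in degree three. For tempered $\pi$, Barthel and Ramakrishnan \cite{BR94} find non-vanishing twists in the range
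\begin{equation}
	\Re(s)>1-\frac{2}{n+1}, \nonumber
\end{equation}
which for $n=3$ is $\Re(s)>\frac12$. The results of Nastasescu \cite{Na16} on $p$-power twists also exclude the centre. Over $\Q$ the central point was reached by Luo \cite{Lu05} for $n=3$ and by Radziwi\l\l\ and Yang \cite{RY23} for $n=4$. Both papers average over moduli with many different prime factors, so they give no information about a fixed tower. We will prove the following.

\begin{theorem}\label{th:main_1}
Let $K$ be an imaginary quadratic field and let $S$ be a finite set of split primes of $K$, no two of which lie above the same rational prime. Let $\pi$ be a unitary cuspidal automorphic representation of $GL_3(\A_K)$ which is tempered at every place. Assume that $\pi_{\infty}$ is induced from the characters $(z/\abs{z})^{2a_i}$, where $a_1>a_2>a_3$ lie in $\frac12+\Z$ and $a_1>0>a_3$. Then
\begin{equation}
	L(\tfrac12,\pi\otimes\chi)\neq 0 \nonumber
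\end{equation}
for all but finitely many finite order Hecke characters $\chi$ of $K$ that are unramified outside $S$.
\end{theorem}

The representation $\pi$ may be arbitrarily ramified in $S$, and there is no condition on the class number or on the residue characteristics. Temperedness is known for all twists of regular algebraic conjugate self-dual representations \cite{Ca12}. It is also known in the next example, where the centre is the only critical point.

\begin{cor}\label{cor:sym}
Let $K$ and $S$ be as in Theorem~\ref{th:main_1}. Let $E/\Q$ be an elliptic curve without complex multiplication, and let $\phi$ be a unitary Hecke character of $K$ with $\phi_{\infty}(z)=(z/\abs{z})^{\pm1}$. Then the order of vanishing of $L(s,\mathrm{Sym}^2E_{/F}\otimes\phi\circ N_{F/K})$ at the central point is bounded as $F$ runs through the finite abelian extensions of $K$ unramified outside $S$.
\end{cor}

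As in \cite{Ro84}, the theorem is deduced from the evaluation of an average over Galois conjugates. This evaluation needs no algebraicity. The characters $\chi_y$ in its statement are defined in Subsection~\ref{sec:not}. If $S=\{\fp\}$, they are the characters of the $\Z_p$-extension unramified outside $\fp$, and the conjugates of $\chi_y$ are the $\chi_{uy}$ with $u\in\Z_p^{\times}$.

\begin{theorem}\label{th:main_2}
Let $S$ be a non-empty finite set of split primes of an imaginary quadratic field $K$, and let $\pi$ be a unitary cuspidal automorphic representation of $GL_3(\A_K)$ which is tempered at every place. Let $U\subset\OO_S^{\times}$ be an open subgroup with Haar probability measure $du$, and let $\fr$ be an integral ideal prime to $S$. Then
\begin{equation}
	\int_U L(\tfrac12,\pi\otimes\chi_{uy})\overline{\chi_{uy}(\fr)}\,du \longrightarrow \frac{\lambda(\fr)}{\sqrt{N\fr}} \quad\text{as }\min_{\fp\in S}\abs{y_{\fp}}_{\fp}\to\infty. \nonumber
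\end{equation}
\end{theorem}

The proof occupies Sections~\ref{sec:formula} and~\ref{sec:application}. The family has about $q$ members and conductor about $q^3$. At this ratio, estimating both halves of the approximate functional equation by absolute values gives an error of the size of the main term. We bound one half without losing any logarithm. In the other half we gain a factor $o(1)$ by playing the multiplicativity of the Hecke eigenvalues against the $p$-adic oscillation of the root numbers.

Let us mention what the method does not give. The error term in Theorem~\ref{th:main_2} is not a power saving. Theorem~\ref{th:main_1} does not cover the cyclotomic $\Z_p$-extension of $K$, whose Galois orbits are much smaller in relation to the conductor. On the other hand, the hypothesis on $\pi_{\infty}$ is only used to know that vanishing at the centre is invariant under Galois conjugation of $\chi$. The conclusion of Theorem~\ref{th:main_1} therefore holds for every tempered $\pi$ for which this consequence of Deligne's conjecture is available.

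\subsection{Notation and prerequisites}\label{sec:not}

We view $K$ as a subfield of $\C$ and write $\OO$, $D$ and $h$ for its ring of integers, discriminant and class number. If $\fp\in S$ has residue characteristic $p$, then $K_{\fp}=\Q_p$. We put
\begin{equation}
	K_S=\prod_{\fp\in S}K_{\fp},\qquad \OO_S=\prod_{\fp\in S}\OO_{\fp}. \nonumber
\end{equation}
Let $\psi=\otimes_v\psi_v$ be the standard character of $\A_{\Q}/\Q$ composed with the trace, and let $\psi_S=\prod_{\fp\in S}\psi_{\fp}$. For $\fp\in S$ the conductor of $\psi_{\fp}$ is $\OO_{\fp}$. The letters $\fa,\fb,\fd,\fe$ denote non-zero integral ideals prime to $S$, and $\fl$ denotes a prime ideal outside $S$. The letter $\fc$ runs through a fixed set of integral ideals prime to $S$ that represent the class group.

Let $\log\colon\OO_S^{\times}\to K_S$ be the $p$-adic logarithm in each component. It has finite kernel. If $M\geq1$ is an integer divisible by $p^2$ for every residue characteristic $p$ of $S$, then $\log$ maps $1+M\OO_S$ onto $M\OO_S$, isometrically in each component. The group
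\begin{equation}
	G_S=\A_K^{\times}\Big/K^{\times}K_{\infty}^{\times}\prod_{v\notin S,\ v<\infty}\OO_v^{\times} \nonumber
\end{equation}
contains $\OO_S^{\times}/\OO^{\times}$ with finite index, and $\OO^{\times}$ is finite. Hence $\log$ extends uniquely to a continuous homomorphism $\ell=(\ell_{\fp})\colon G_S\to K_S$, which again has finite kernel. We evaluate $\ell$ on ideals prime to $S$ in the usual way, so that
\begin{equation}
	\ell(\alpha\OO)=-\log\alpha\quad\text{for $\alpha\in K^{\times}$ prime to $S$}. \label{eq:principal}
\end{equation}
For $y\in K_S$ we define the finite order Hecke character
\begin{equation}
	\chi_y=\psi_S(y\,\ell(\cdot)). \nonumber
\end{equation}
We write $y\to\infty$ if all the integers $n_{\fp}=-v_{\fp}(y_{\fp})$ tend to infinity, and we call $y$ large if they are all sufficiently large. For large $y$ the conductor of $\chi_y$ is
\begin{equation}
	\fq=\prod_{\fp\in S}\fp^{n_{\fp}},\quad\text{and we put}\quad q=N\fq. \nonumber
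\end{equation}

All $L$-functions are finite parts, normalized to have centre $\frac12$. We write $\lambda(\fa)$ for the Dirichlet coefficients of $L(s,\pi)$. They are multiplicative, and temperedness gives
\begin{equation}
	\abs{\lambda(\fl^k)}\leq\binom{k+2}{2}\leq 3^k,\qquad \lambda(\fa)\ll_{\epsilon}N\fa^{\epsilon}. \label{eq:ram}
\end{equation}
The Rankin--Selberg $L$-function $L(s,\pi\times\tilde{\pi})$ has a simple pole at $s=1$. Together with \eqref{eq:ram} this implies the standard estimates
\begin{equation}
	\sum_{N\fa\leq Y}\abs{\lambda(\fa)}^2\ll Y,\qquad \sum_{N\fl\leq Y}\frac{\abs{\lambda(\fl)}}{N\fl}\leq\sum_{N\fl\leq Y}\frac{1+\abs{\lambda(\fl)}^2}{2N\fl}\leq\log\log Y+O(1). \label{eq:RS}
\end{equation}
Implied constants may always depend on $K$, $S$, $\pi$, $U$ and $\fr$.

\section{A summation formula for Galois averages}\label{sec:formula}

In this section we express the average in Theorem~\ref{th:main_2} as a main term, a sum over finitely many arithmetic progressions, and a dual sum with an explicit kernel. The outcome is recorded in Proposition~\ref{pr:formula}.

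An open subgroup of $\OO_S^{\times}$ is a finite union of cosets of a group $1+M\OO_S$, and a change of coset amounts to a change of $y$. We may therefore assume that
\begin{equation}
	U=1+M\OO_S \nonumber
\end{equation}
with $M$ as in Subsection~\ref{sec:not}. Then $du$ is also invariant under translation by $M\OO_S$.

We will use the stability theorem of Jacquet and Shalika \cite{JS85}. If $\fp\in S$ and $\mu$ is a sufficiently ramified character of $K_{\fp}^{\times}$, then $\pi_{\fp}\otimes\mu$ and its contragredient have trivial $L$-factors, and
\begin{equation}
	\epsilon(s,\pi_{\fp}\otimes\mu,\psi_{\fp})=\epsilon(s,\mu,\psi_{\fp})^2\,\epsilon(s,\omega_{\fp}\mu,\psi_{\fp}). \label{eq:stability}
\end{equation}
Here $\omega_{\fp}$ is the central character of $\pi_{\fp}$. In particular, for large $y$ the conductor of $L(s,\pi\otimes\chi_y)$ is $Cq^3$, where $C$ does not depend on $y$. We denote its root number by $\varepsilon(y)$.

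Fix a smooth function $V\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Our starting point is an unbalanced approximate functional equation.

\begin{lemma}\label{lm:afe}
There is a smooth function $\tilde{V}$ on $(0,\infty)$, with $\tilde{V}(t)\ll(1+t)^{-2}$, such that for all large $y$ and all $B\geq1$ we have
\begin{equation}
	L(\tfrac12,\pi\otimes\chi_y)=\sum_{\fa}\frac{\lambda(\fa)\chi_y(\fa)}{\sqrt{N\fa}}V\left(\frac{BN\fa}{q^2}\right)+\varepsilon(y)\sum_{\fa}\frac{\overline{\lambda(\fa)\chi_y(\fa)}}{\sqrt{N\fa}}\tilde{V}\left(\frac{N\fa}{Bq}\right). \nonumber
\end{equation}
\end{lemma}
\begin{proof}
The Mellin transform $\widehat{V}$ decays rapidly in vertical strips. Its only pole is at $s=0$, and it is simple with residue $1$. The first sum equals
\begin{equation}
	\frac{1}{2\pi i}\int_{(2)}L(\tfrac12+s,\pi\otimes\chi_y)\left(\frac{q^2}{B}\right)^s\widehat{V}(s)\,ds. \nonumber
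\end{equation}
We move the contour to $\Re(s)=-2$, replace $s$ by $-s$ and apply the functional equation. This gives the identity with
\begin{equation}
	\tilde{V}(t)=-\frac{1}{2\pi i}\int_{(2)}\frac{L(\frac12+s,\tilde{\pi}_{\infty})}{L(\frac12-s,\pi_{\infty})}\left(\frac{C}{t}\right)^s\widehat{V}(-s)\,ds. \nonumber
\end{equation}
The bound is clear for $t\geq1$. For $t<1$ we move the contour to $\Re(s)=-\frac14$. Since $\pi_{\infty}$ is tempered, only the pole at $s=0$ is crossed.
\end{proof}

\subsection{Averaging the first sum}

Orthogonality of additive characters gives
\begin{equation}
	\int_U\chi_{uy}(\fa)\overline{\chi_{uy}(\fr)}\,du=\begin{cases}\chi_y(\fa)\overline{\chi_y(\fr)}&\text{if }\ell(\fa)-\ell(\fr)\in M^{-1}\fq\OO_S,\\0&\text{otherwise.}\end{cases} \label{eq:orth}
\end{equation}
Let $\mathcal{N}$ be the set of ideals $\fa\neq\fr$ that satisfy the condition in \eqref{eq:orth}. By a \emph{progression modulo $\fq$} we mean a set of ideals of the form
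\begin{equation}
	\mathcal{A}=\{\alpha\fc^{-1}\colon\alpha\in\alpha_0+\fc\fq\},\quad\text{with $\alpha_0\in\fc$ prime to $S$}. \nonumber
\end{equation}
For large $y$ the units of $\OO$ are distinct modulo $\fq$, so different $\alpha$ give different ideals. The condition $\fd\mid\alpha\fc^{-1}$ restricts $\alpha$ to a coset of the lattice $\fc\fd\fq\subset\C$. Up to similarity there are only $h$ such lattices. Counting lattice points in a disc therefore gives, uniformly in all parameters,
\begin{equation}
	\#\{\fa\in\mathcal{A}\colon\fd\mid\fa,\ N\fa\leq Y\}=\frac{Z}{N\fd}+O\left(\sqrt{\frac{Z}{N\fd}}+1\right),\qquad Z=\frac{2\pi Y}{\sqrt{\abs{D}}\,q}. \label{eq:count}
\end{equation}

\begin{lemma}\label{lm:separation}
For every $\fp\in S$ the map $\ell_{\fp}$ is injective on ideals prime to $S$. For large $y$ the set $\mathcal{N}$ is contained in a union of $O(1)$ progressions modulo $\fq$. There is a constant $c>0$ such that $N\fa\gg q^c$ for all $\fa\in\mathcal{N}$.
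\end{lemma}
\begin{proof}
Suppose that $\ell_{\fp}(\fa)=\ell_{\fp}(\fb)$ and write $(\fa\fb^{-1})^h=\gamma\OO$. By \eqref{eq:principal} the $\fp$-adic logarithm of $\gamma$ vanishes. So $\gamma$ is a root of unity, and $\fa=\fb$.

If $\alpha\fc^{-1}\in\mathcal{N}$, then $\log\alpha$ is determined modulo $M^{-1}\fq\OO_S$. This leaves $O(1)$ possibilities for $\alpha$ modulo $\fq$, which is the second claim.

For the last claim write $\fa^h=\alpha\OO$ and $\fr^h=\rho\OO$, and put $w=M[\OO_S^{\times}:U]$. Then $(\alpha/\rho)^w$ lies in $U$ and its logarithm lies in $\fq\OO_S$. Hence $\alpha^w-\rho^w\in\fq$. This element is non-zero because $\fa\neq\fr$. Thus $\abs{\alpha^w-\rho^w}^2\geq q$, and $N\fa\gg q^{1/(hw)}$.
\end{proof}

\subsection{Averaging the dual sum}

We need to know how the root number changes under a small perturbation of $y$. Put
\begin{equation}
	m_{\fp}=\lfloor n_{\fp}/2\rfloor-1,\qquad\fs=\prod_{\fp\in S}\fp^{m_{\fp}}, \nonumber
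\end{equation}
so that $N\fs\asymp q^{\frac12}$. Let $z\in\fs^{-1}\OO_S$. We compare the local $\epsilon$-factors of $\pi\otimes\chi_y$ and $\pi\otimes\chi_y\chi_z$ one place at a time.

\subsubsection{The places outside $S$}

The character $\chi_z$ is trivial at the archimedean place. At a finite place $v\notin S$ both $\chi_y$ and $\chi_z$ are unramified. Twisting by $\chi_z$ then multiplies the $\epsilon$-factor by $\chi_z(\varpi_v)^{a(\pi_v)+3d_v}$, where $\varpi_v$ is a uniformizer, $a(\pi_v)$ is the conductor exponent of $\pi_v$, and $d_v$ is the exponent of the different. Altogether these places contribute the factor $\chi_z(b)$, for an idele $b$ that depends on neither $y$ nor $z$.

\subsubsection{The places in $S$}

Fix $\fp\in S$ and write $n=n_{\fp}$ and $m=m_{\fp}$. Let $\mu$ be the component of $\chi_y$ at $\fp$. Since $n-m\geq\frac n2+1$, we have
\begin{equation}
	\mu(1+t)=\psi_{\fp}(y_{\fp}\log(1+t))=\psi_{\fp}(y_{\fp}t)\quad\text{for }t\in p^{n-m}\Z_p, \nonumber
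\end{equation}
also when $p=2$. Let $\xi$ be a unitary character of $\Q_p^{\times}$ that is trivial on $1+p^m\Z_p$. Then
\begin{equation}
	\epsilon(\tfrac12,\mu\xi,\psi_{\fp})=p^{-\frac n2}\int_{p^{-n}\Z_p^{\times}}(\mu\xi)^{-1}(x)\psi_{\fp}(x)\,dx. \nonumber
\end{equation}
Replacing $x$ by $x(1+t)$ with $t\in p^{n-m}\Z_p$ multiplies the integrand by $\psi_{\fp}((x-y_{\fp})t)$. After averaging over $t$, only $x\in y_{\fp}(1+p^m\Z_p)$ remain. We arrive at the well-known formula
\begin{equation}
	\epsilon(\tfrac12,\mu\xi,\psi_{\fp})=\xi(y_{\fp})^{-1}\epsilon(\tfrac12,\mu,\psi_{\fp}), \nonumber
\end{equation}
compare \cite{De73}. For large $y$ it applies to $\omega_{\fp}$, to the component of $\chi_z$ at $\fp$, and to their product. By \eqref{eq:stability} the place $\fp$ contributes the factor $\chi_z(y_{\fp})^{-3}$.

\subsubsection{The kernel}

We regard $y$ as an idele supported on $S$ and put $\beta=\ell(b)-3\ell(y)$. The preceding computations, with $uy$ in place of $y$, show that
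\begin{equation}
	\varepsilon(uy+z)=\varepsilon(uy)\,\psi_S\big(z(\beta-3\log u)\big)\quad\text{for }u\in U,\ z\in\fs^{-1}\OO_S. \label{eq:root}
\end{equation}
For $x\in K_S$ we define
\begin{align}
	H(x)&=q^{\frac12}\int_U\varepsilon(uy)\psi_S(-uyx)\,du, \nonumber\\
	U(x)&=\{u\in U\colon 3\log u\equiv\beta-x\bmod\fs\OO_S\}. \nonumber
\end{align}

\begin{lemma}[$p$-adic stationary phase]\label{lm:kernel}
For large $y$ we have $H(x)\ll1$, and $H(x)=0$ if $U(x)$ is empty. Let $\fp\in S$ and $j\geq1$, and let $y$ be large in terms of $j$. Then for all $t\in\fq\fp^{-j}\OO_S$ we have $U(x+t)=U(x)$ and
\begin{equation}
	H(x+t)=H(x)\psi_S(-uyt)\quad\text{for every }u\in U(x). \label{eq:shift}
\end{equation}
\end{lemma}
\begin{proof}
For large $y$ and $z\in\fs^{-1}\OO_S$ the translation $u\mapsto u+z/y$ preserves $U$. By \eqref{eq:root} it multiplies the integrand by $\psi_S(z(\beta-3\log u-x))$. Averaging over $z$ gives
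\begin{equation}
	H(x)=q^{\frac12}\int_{U(x)}\varepsilon(uy)\psi_S(-uyx)\,du. \nonumber
\end{equation}
Any two elements of $U(x)$ are congruent modulo $3^{-1}\fs\OO_S$. So $U(x)$ has measure $O(q^{-\frac12})$, and $H(x)\ll1$.

Now assume that $m_{\fp}\geq j+1$. Then $t\in\fs\OO_S$, whence $U(x+t)=U(x)$. The value $\psi_S(-uyt)$ depends only on $u$ modulo $\fp^j$, so it is constant on $U(x)$. This proves \eqref{eq:shift}.
\end{proof}

\subsection{Summary}

We apply Lemma~\ref{lm:afe} to $\chi_{uy}$, multiply by $\overline{\chi_{uy}(\fr)}$ and integrate over $U$. In view of \eqref{eq:orth} and the definition of $H$ we obtain the following.

\begin{prop}\label{pr:formula}
Let $B\geq1$, and let $y$ be large in terms of $B$. Then
\begin{equation}
	\int_U L(\tfrac12,\pi\otimes\chi_{uy})\overline{\chi_{uy}(\fr)}\,du=\frac{\lambda(\fr)}{\sqrt{N\fr}}+\mathcal{R}_B+\mathcal{D}_B, \nonumber
\end{equation}
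where
\begin{equation}
	\abs{\mathcal{R}_B}\leq\sum_{\substack{\fa\in\mathcal{N}\\N\fa\leq q^2/B}}\frac{\abs{\lambda(\fa)}}{\sqrt{N\fa}},\qquad \mathcal{D}_B=\frac1q\sum_{\fa}\overline{\lambda(\fa)}H(\ell(\fa\fr))W_B\left(\frac{N\fa}{q}\right), \nonumber
\end{equation}
and $W_B(t)=t^{-\frac12}\tilde{V}(t/B)$.
\end{prop}

\section{Application to the non-vanishing problem}\label{sec:application}

We now prove Theorem~\ref{th:main_2} and then deduce Theorem~\ref{th:main_1} and its corollary.

\subsection{Sketch of proof}

The set $\mathcal{N}$ has density about $q^{-1}$ and the kernel $H$ is bounded. The best that can be expected from taking absolute values is therefore
\begin{equation}
	\mathcal{R}_B\ll B^{-\frac12},\qquad\mathcal{D}_B\ll B^{\frac12}, \nonumber
\end{equation}
and no choice of $B$ makes both terms small.

The first step is to prove the bound for $\mathcal{R}_B$ exactly as displayed, without a factor $q^{\epsilon}$. This requires a version of Shiu's theorem \cite{Sh80} for ideals, which is given in Appendix~\ref{app:shiu}.

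It then suffices to show that $\mathcal{D}_B=o(1)$ for each fixed $B$. The second step is to show that the functions $\fb\mapsto H(\ell(\fl\fb\fr))$, for different primes $\fl$, are asymptotically orthogonal on ideals of norm about $q$. By \eqref{eq:shift} the product of two of them is an additive character on each coset of $\fq\fp^{-j}$. Its frequency behaves like $\alpha^{-2/3}$ for $\fb=\alpha\fc^{-1}$, so it does not concentrate on few values.

The third step turns this orthogonality into cancellation against $\lambda$. We use the argument of Daboussi and K\'atai \cite{Ka86}, see also \cite{BSZ13}. Versions of it have been applied to Hecke eigenvalues in \cite{CPZ} and to trace functions in \cite{KoSh20}.

In the last step we pass from one Galois conjugate to all of them, using known rationality results for $GL_3\times GL_2$.

\subsection{The sum over progressions}

\begin{lemma}\label{lm:first}
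We have $\limsup_{y\to\infty}\abs{\mathcal{R}_B}\ll B^{-\frac12}$, with an implied constant independent of $B$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:separation} we may restrict to one progression and to $N\fa\gg q^c$. We split the sum into ranges $Y/2<N\fa\leq Y$, where $Y=2^{-k}q^2/B$ and $k\geq0$. If $Y<q^{\frac32}$, then \eqref{eq:ram} and \eqref{eq:count} bound the contribution of such a range by
\begin{equation}
	O_{\epsilon}\left(Y^{\epsilon-\frac12}\left(1+\frac Yq\right)\right). \nonumber
\end{equation}
These ranges contribute $O(q^{-\frac c3}+q^{-\frac15})$ in total. If $Y\geq q^{\frac32}$, then Lemma~\ref{lm:shiu} gives the bound $O(Y^{\frac12}/q)$. The sum of these bounds over $k$ is $O(B^{-\frac12})$.
\end{proof}

\subsection{Correlations of the kernel}

\begin{lemma}\label{lm:corr}
Let $W\in\mathcal{C}_c^{\infty}(0,\infty)$, and let $x_1,x_2\in K_S$ have different components at some $\fp\in S$. Then
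\begin{equation}
	\sum_{\fb}H(x_1+\ell(\fb))\overline{H(x_2+\ell(\fb))}\,W\left(\frac{N\fb}{q}\right)=o(q)\quad\text{as }y\to\infty. \nonumber
\end{equation}
\end{lemma}
\begin{proof}
In this proof the implied constants may depend on $W$, $x_1$ and $x_2$. We treat one ideal class at a time and write $\fb=\alpha\fc^{-1}$. After replacing $x_i$ by $x_i-\ell(\fc)$ we have to estimate
\begin{equation}
	\Sigma=\sum_{\alpha\in\fc}g(\alpha)W\left(\frac{\abs{\alpha}^2}{qN\fc}\right),\qquad g(\alpha)=H(x_1-\log\alpha)\overline{H(x_2-\log\alpha)}. \nonumber
\end{equation}
Here we set $g(\alpha)=0$ if $\alpha$ is not prime to $S$. Let $p=N\fp$, let $j$ be a large integer, and let $y$ be large in terms of $j$. No implied constant will depend on $j$.

If $g(\alpha)\neq0$, we choose $u_i\in U(x_i-\log\alpha)$ for $i=1,2$ and put
\begin{equation}
	\kappa(\alpha)=\frac{u_1-u_2}{\alpha}\in\OO_S/\fp^j\OO_S. \nonumber
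\end{equation}
Let $\tau\in\Lambda=\fc\fq\fp^{-j}$. Then $\log(\alpha+\tau)\equiv\log\alpha+\tau/\alpha$ modulo $\fq\OO_S$ for $\alpha$ prime to $S$. By Lemma~\ref{lm:kernel} the support of $g$ is invariant under $\Lambda$, and on the support we have
\begin{equation}
	g(\alpha+\tau)=g(\alpha)\psi_S(\kappa(\alpha)y\tau). \label{eq:linear}
\end{equation}

We claim that every fibre of $\kappa$ lies in $O(1)$ residue classes modulo $\fp^j$. To see this we work in the component at $\fp$. By the definition of $U(x)$ we have
\begin{equation}
	3\log u_i\equiv\beta-x_i+\log\alpha\pmod{p^{m_{\fp}}}. \label{eq:stat}
\end{equation}
Thus $3\log(u_1/u_2)\equiv x_2-x_1$ modulo $p^{m_{\fp}}$. For large $y$ it follows that the class of $u_1/u_2-1$ modulo $p^j$ does not depend on $\alpha$, and that $u_1/u_2-1$ has the fixed valuation $e=v_{\fp}((x_2-x_1)/3)$. Suppose that $\kappa(\alpha)=\kappa(\alpha')$, and let $u_2'$ belong to $\alpha'$. Then $u_2/\alpha\equiv u_2'/\alpha'$ modulo $p^{j-e}$, so that
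\begin{equation}
	\log(u_2/u_2')\equiv\log(\alpha/\alpha')\pmod{p^{j-e}}. \nonumber
\end{equation}
On the other hand, \eqref{eq:stat} gives $3\log(u_2/u_2')\equiv\log(\alpha/\alpha')$ to the same modulus. Hence $2\log(\alpha/\alpha')\equiv0$ modulo $p^{j-e}$, and the claim follows. In particular, each value of $\kappa$ is taken by $O(qp^{-j})$ of the $\alpha$ that occur in $\Sigma$.

Now consider the set of shifts
\begin{equation}
	\mathcal{T}=\{\tau\in\Lambda\colon\abs{\tau}\leq p^{-\frac j4}q^{\frac12}\},\qquad\#\mathcal{T}\asymp p^{\frac j2}. \nonumber
\end{equation}
Non-zero elements of $\fc\fq$ have absolute value at least $q^{\frac12}$, so the elements of $\mathcal{T}$ are distinct modulo $\fc\fq$. Multiplication by $y$ identifies $\Lambda/\fc\fq$ with $\fp^{-j}\OO_S/\OO_S$. Put
\begin{equation}
	T(\kappa)=\frac{1}{\#\mathcal{T}}\sum_{\tau\in\mathcal{T}}\psi_S(\kappa y\tau). \nonumber
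\end{equation}
Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}
	\sum_{\kappa\bmod\fp^j}\abs{T(\kappa)}^2=\frac{p^j}{\#\mathcal{T}},\qquad\sum_{\kappa\bmod\fp^j}\abs{T(\kappa)}\ll p^{\frac{3j}{4}}. \nonumber
\end{equation}

We replace $\alpha$ by $\alpha+\tau$ in $\Sigma$ and average over $\tau\in\mathcal{T}$. The shift changes the smooth weight by $O(p^{-\frac j4})$, and there are $O(q)$ terms. By \eqref{eq:linear} we conclude that
\begin{equation}
	\Sigma\ll\sum_{\substack{\abs{\alpha}^2\ll q\\g(\alpha)\neq0}}\abs{T(\kappa(\alpha))}+qp^{-\frac j4}\ll qp^{-j}\sum_{\kappa\bmod\fp^j}\abs{T(\kappa)}+qp^{-\frac j4}\ll qp^{-\frac j4}. \nonumber
\end{equation}
Since $j$ is arbitrary, $\Sigma=o(q)$.
\end{proof}

\subsection{Cancellation in the dual sum}

\begin{lemma}\label{lm:katai}
Let $W\in\mathcal{C}_c^{\infty}(0,\infty)$ and put $\Phi(\fa)=H(\ell(\fa\fr))W(N\fa/q)$. Then
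\begin{equation}
	\mathcal{S}=\sum_{\fa}\overline{\lambda(\fa)}\Phi(\fa)=o(q)\quad\text{as }y\to\infty. \nonumber
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal{P}$ be a finite set of primes outside $S$ such that
\begin{equation}
	A=\sum_{\fl\in\mathcal{P}}\frac{1}{N\fl}\left(1-\frac{1}{N\fl}\right)\geq1. \nonumber
\end{equation}
We take $y$ large in terms of $\mathcal{P}$. The implied constants may depend on $W$ but not on $\mathcal{P}$.

Let $\nu(\fa)$ be the number of $\fl\in\mathcal{P}$ that divide $\fa$ exactly once. These divisibility conditions are independent with respect to natural density, and so
\begin{equation}
	\sum_{N\fa\ll q}(\nu(\fa)-A)^2\ll Aq. \nonumber
\end{equation}
The function $\Phi$ is bounded and supported on $N\fa\ll q$. The Cauchy--Schwarz inequality and \eqref{eq:RS} therefore yield
\begin{align}
	A\,\mathcal{S}&=\sum_{\fa}\nu(\fa)\overline{\lambda(\fa)}\Phi(\fa)+O(A^{\frac12}q)\nonumber\\
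	&=\sum_{\fl\in\mathcal{P}}\sum_{\fl\nmid\fb}\overline{\lambda(\fl)\lambda(\fb)}\Phi(\fl\fb)+O(A^{\frac12}q). \nonumber
\end{align}
By the same two inequalities and \eqref{eq:ram}, the cost of dropping the condition $\fl\nmid\fb$ is
\begin{equation}
	\ll\sum_{\fl}\left(\frac{q}{N\fl}\right)^{\frac12}\left(\frac{q}{N\fl^2}\right)^{\frac12}\ll q. \nonumber
\end{equation}
Next we apply Cauchy--Schwarz to the sum over $\fb$, which removes $\lambda(\fb)$. Since $\abs{\lambda(\fl)}\leq3$, we get
\begin{equation}
	A\,\mathcal{S}\ll q^{\frac12}\Bigg(\sum_{\fl_1,\fl_2\in\mathcal{P}}\Bigg\vert\sum_{\fb}\Phi(\fl_1\fb)\overline{\Phi(\fl_2\fb)}\Bigg\vert\Bigg)^{\frac12}+A^{\frac12}q. \nonumber
\end{equation}
The terms with $\fl_1=\fl_2$ contribute $O(Aq)$ to the expression in brackets. If $\fl_1\neq\fl_2$, then the elements $x_i=\ell(\fl_i\fr)$ differ in every component by Lemma~\ref{lm:separation}. Lemma~\ref{lm:corr}, with the weight $t\mapsto W(tN\fl_1)\overline{W(tN\fl_2)}$, shows that the inner sum is $o(q)$. Hence
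\begin{equation}
	\limsup_{y\to\infty}\frac{\abs{\mathcal{S}}}{q}\ll A^{-\frac12}. \nonumber
\end{equation}
As $\sum_{\fl}N\fl^{-1}$ diverges, we can take $A$ as large as we like.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main_2}]
Fix $B\geq1$ and $0<\delta<1$. Let $\Psi\in\mathcal{C}_c^{\infty}(0,\infty)$ take values in $[0,1]$ and equal $1$ on $[\delta,\delta^{-1}]$. By Lemma~\ref{lm:katai} the weight $\Psi W_B$ contributes $o(1)$ to $\mathcal{D}_B$. For the weight $(1-\Psi)W_B$ we use $H\ll1$, the estimate $\sum_{N\fa\leq Y}\abs{\lambda(\fa)}\ll Y$, and $W_B(t)\ll t^{-\frac12}(1+t/B)^{-2}$. Its contribution is $O(\delta^{\frac12}+B^2\delta^{\frac32})$. Letting first $y\to\infty$ and then $\delta\to0$ shows that $\mathcal{D}_B\to0$.

Proposition~\ref{pr:formula} and Lemma~\ref{lm:first} now give
\begin{equation}
	\limsup_{y\to\infty}\abs{\int_U L(\tfrac12,\pi\otimes\chi_{uy})\overline{\chi_{uy}(\fr)}\,du-\frac{\lambda(\fr)}{\sqrt{N\fr}}}\ll B^{-\frac12}. \nonumber
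\end{equation}
The left hand side does not depend on $B$, so it is zero.
\end{proof}

\subsection{From one conjugate to all}

We say that an automorphic representation of $GL_n(\A_K)$ has exponents $a_1,\dots,a_n$ if its archimedean component is induced from the characters $(z/\abs{z})^{2a_i}$. We need the following special case of the rationality theorems of Grobner \cite{Gr18} and of Li, Liu and Sun \cite{LLS24}.

\begin{theorem}\label{th:rational}
Let $\Pi$ be a unitary cuspidal automorphic representation of $GL_3(\A_K)$ with integral exponents $A_1>A_2>A_3$. Let $\Pi'=\xi_1\boxplus\xi_2$ be an isobaric sum of two unitary Hecke characters, with exponents $B_1>B_2$ in $\frac12+\Z$. Assume that
\begin{equation}
	A_1>-B_2>A_2>-B_1>A_3. \label{eq:interlace}
\end{equation}
Then there are non-zero periods $\Omega(\cdot,\cdot)$ such that
\begin{equation}
	\sigma\left(\frac{L(\frac12,\Pi\times\Pi')}{\Omega(\Pi,\Pi')}\right)=\frac{L(\frac12,{}^{\sigma}\Pi\times{}^{\sigma}\Pi')}{\Omega({}^{\sigma}\Pi,{}^{\sigma}\Pi')}\quad\text{for all }\sigma\in\Aut(\C/K). \nonumber
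\end{equation}
Here ${}^{\sigma}\Pi$ and ${}^{\sigma}\Pi'$ are the automorphic representations whose finite parts are the $\sigma$-conjugates of those of $\Pi$ and $\Pi'$.
\end{theorem}

Following an idea of Mahnkopf \cite{Ma98}, we isolate a factor of degree three by means of an auxiliary character. Theorem~\ref{th:main_2} supplies a suitable one.

\begin{lemma}\label{lm:galois}
Let $\pi$ be as in Theorem~\ref{th:main_1}. There is a number field $F_0$ with the following property. If $\chi$ is a finite order Hecke character with $L(\frac12,\pi\otimes\chi)=0$, then $L(\frac12,\pi\otimes(\sigma\circ\chi))=0$ for all $\sigma\in\Aut(\C/F_0)$.
\end{lemma}
\begin{proof}
Each of the intervals $(a_3,a_2)$ and $(a_2,a_1)$ contains an integer, and one of them contains $0$. Choose $k\in\Z$ such that $-k$ lies in the other. Let $\phi$ and $\eta$ be unitary Hecke characters with exponents $\frac12$ and $k$. By Theorem~\ref{th:main_2}, applied to $\pi\otimes\eta$ with $\fr=\OO$, we may multiply $\eta$ by a character of finite order so that
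\begin{equation}
	L(\tfrac12,\pi\otimes\eta)\neq0. \label{eq:aux}
\end{equation}

Put $\Pi=\pi\otimes\phi^{-1}$ and $\Pi'_{\chi}=\phi\chi\boxplus\phi\eta$. The exponents of $\Pi$ are the integers $a_i-\frac12$, and those of $\Pi'_{\chi}$ are $\frac12$ and $\frac12+k$. The choice of $k$ gives \eqref{eq:interlace}. Moreover,
\begin{equation}
	L(\tfrac12,\Pi\times\Pi'_{\chi})=L(\tfrac12,\pi\otimes\chi)L(\tfrac12,\pi\otimes\eta). \label{eq:factor}
\end{equation}

The finite part of $\Pi'_{\chi}$ is the unnormalized induction of $\phi\chi\abs{\cdot}^{\frac12}\otimes\phi\eta\abs{\cdot}^{-\frac12}$. The Hecke characters $\phi\abs{\cdot}^{\frac12}$ and $\phi\eta\abs{\cdot}^{-\frac12}$ are algebraic, so their values on the finite ideles lie in a number field. The representation $\Pi$ is regular algebraic, so its field of rationality is a number field \cite{Cl90}. Let $F_0$ be the compositum of $K$ and these fields. For $\sigma\in\Aut(\C/F_0)$ we have ${}^{\sigma}\Pi=\Pi$ and ${}^{\sigma}\Pi'_{\chi}=\Pi'_{\sigma\circ\chi}$. The lemma follows from Theorem~\ref{th:rational}, \eqref{eq:aux} and \eqref{eq:factor}.
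\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main_1}]
We may assume that $S$ is non-empty. Since $\ell$ has finite kernel, every finite order character of $G_S$ can be written as $\chi_0\chi_y$, with $y\in K_S$ and with $\chi_0$ in a fixed finite set. The character $\chi_y$ is the product over $\fp\in S$ of the characters $\psi_{\fp}(y_{\fp}\ell_{\fp}(\cdot))$. The factor at $\fp$ is unramified outside $\fp$, and it runs through a finite set when $\abs{y_{\fp}}_{\fp}$ is bounded.

Suppose that infinitely many twists vanish. We pass to a subsequence along which each $\abs{y_{\fp}}_{\fp}$ is either bounded or tends to infinity. We absorb the bounded factors into $\chi_0$, remove the corresponding primes from $S$, and pass to a further subsequence on which $\chi_0$ is constant. The set $S$ remains non-empty. After replacing $\pi$ by $\pi\otimes\chi_0$ we have
\begin{equation}
	L(\tfrac12,\pi\otimes\chi_y)=0\quad\text{along a sequence }y\to\infty. \nonumber
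\end{equation}

Let $F_0$ be the field from Lemma~\ref{lm:galois}. The residue characteristics of the primes in $S$ are distinct. Hence the cyclotomic character maps $\Aut(\C/F_0)$ onto an open subgroup $U$ of $\prod_p\Z_p^{\times}=\OO_S^{\times}$. If $\sigma$ is mapped to $u$, then $\sigma\circ\chi_y=\chi_{uy}$. By Lemma~\ref{lm:galois} we have $L(\frac12,\pi\otimes\chi_{uy})=0$ for all $u\in U$ and all $y$ in the sequence. This contradicts Theorem~\ref{th:main_2} with $\fr=\OO$, according to which the average of these values tends to $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
The curve $E$ corresponds to a cuspidal representation of $GL_2(\A_{\Q})$ that is tempered at every place and is not dihedral. Its symmetric square is cuspidal on $GL_3$ by \cite{GJ78}. It remains cuspidal after quadratic base change to $K$, because $3$ is odd \cite{AC89}. The base change $\Pi$ is tempered at every place and has exponents $1,0,-1$. So $\pi=\Pi\otimes\phi$ has exponents $\frac32,\frac12,-\frac12$ or $\frac12,-\frac12,-\frac32$, and Theorem~\ref{th:main_1} applies. The $L$-function in the corollary is the product of the $L(s,\pi\otimes\chi)$ over the characters $\chi$ of $\mathrm{Gal}(F/K)$. The factors that vanish at $s=\frac12$ belong to a finite set that does not depend on $F$.
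\end{proof}

\appendix

\section{Hecke eigenvalues in a progression}\label{app:shiu}

The following estimate is an analogue for ideals of Shiu's theorem \cite{Sh80}. The proof is Shiu's. We include it because we need uniformity in the modulus $\fq$.

\begin{lemma}\label{lm:shiu}
Let $y$ be large, let $\mathcal{A}$ be a progression modulo $\fq$, and let $Y\geq q^{\frac32}$. Then
\begin{equation}
	\sum_{\fa\in\mathcal{A},\ N\fa\leq Y}\abs{\lambda(\fa)}\ll\frac Yq. \nonumber
\end{equation}
\end{lemma}
\begin{proof}
Let $Z\asymp Y/q$ be as in \eqref{eq:count}, so that $Z\gg Y^{\frac13}$, and put $R=Y^{\frac{1}{100}}$. Let $N\fb\leq R$ and $2\leq t\leq R$. Selberg's sieve and \eqref{eq:count} give
\begin{equation}
	\#\{\fe\colon\fb\fe\in\mathcal{A},\ N(\fb\fe)\leq Y,\ \fl\mid\fe\Rightarrow N\fl>t\}\ll\frac{Z}{N\fb\log t}+R^3Z^{\frac12}\ll\frac{Z}{N\fb\log t}. \label{eq:sieve}
\end{equation}

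Order the prime ideals by norm, breaking ties in a fixed way, and write $\fa=\fl_1^{k_1}\fl_2^{k_2}\cdots$ in this order. Let $\fb=\fl_1^{k_1}\cdots\fl_i^{k_i}$ be the longest initial product of norm at most $R$. Put $\fe=\fa\fb^{-1}$ and $P=N\fl_{i+1}$, with $P=\infty$ if $\fe=\OO$. By \eqref{eq:ram},
\begin{equation}
	\abs{\lambda(\fa)}\leq\abs{\lambda(\fb)}\,3^{\log Y/\log P}. \label{eq:split}
\end{equation}
We distinguish four cases.

\emph{Case 1: $P>R^{\frac12}$.} By \eqref{eq:split}, \eqref{eq:sieve} and \eqref{eq:RS} the contribution is
\begin{equation}
	\ll\frac{Z}{\log R}\sum_{N\fb\leq R}\frac{\abs{\lambda(\fb)}}{N\fb}\ll Z. \nonumber
\end{equation}

\emph{Case 2: $P\leq R^{\frac12}$ and $N\fb\leq R^{\frac12}$.} The maximality of $\fb$ shows that $\fa$ is divisible by a power $\fl_{i+1}^k$ with $k\geq2$ and with norm in $(R^{\frac12},R]$. By \eqref{eq:count} there are $O(ZR^{-\frac14})$ such $\fa$. By \eqref{eq:ram} they contribute $O(Z)$.

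\emph{Case 3: $P\leq(\log Y)^2$ and $N\fb>R^{\frac12}$.} By \eqref{eq:count} and Rankin's trick the number of such $\fa$ is
\begin{equation}
	\ll ZR^{-\frac18}\prod_{N\fl\leq(\log Y)^2}\big(1-N\fl^{-\frac34}\big)^{-1}\ll ZR^{-\frac19}. \nonumber
\end{equation}
Again they contribute $O(Z)$.

\emph{Case 4: $(\log Y)^2<P\leq R^{\frac12}$ and $N\fb>R^{\frac12}$.} Define the integer $r\geq2$ by $R^{\frac{1}{r+1}}<P\leq R^{\frac1r}$, and put $\theta=400r/\log R$. Then $\theta\leq200/\log\log Y$, so we may assume that $\theta\leq\frac14$. All prime factors of $\fb$ satisfy $N\fl\leq R^{\frac1r}$, and for such primes $N\fl^{\theta}=1+O(\theta\log N\fl)$. For the ideals $\fb$ that occur with a given $r$, Rankin's trick, \eqref{eq:ram} and \eqref{eq:RS} give
\begin{equation}
	\sum_{\fb}\frac{\abs{\lambda(\fb)}}{N\fb}\ll R^{-\frac{\theta}{2}}\exp\Bigg(\sum_{N\fl\leq R^{1/r}}\frac{\abs{\lambda(\fl)}}{N\fl^{1-\theta}}\Bigg)\ll e^{-200r}\log R. \nonumber
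\end{equation}
We use \eqref{eq:split}, and \eqref{eq:sieve} with $t=R^{\frac{1}{r+1}}$. The contribution of this case is then
\begin{equation}
	\ll Z\sum_{r\geq2}(r+1)3^{100(r+1)}e^{-200r}\ll Z. \nonumber
\end{equation}
This completes the proof.
\end{proof}

\end{document}
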